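\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\vc}[1]{\boldsymbol{#1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\ez}{\vc{e}_3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\title{On the suppression of thermal convection by fast rotation at finite Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that fast rotation stabilizes a fluid heated from below against disturbances of any size. In a periodic layer with no-slip or stress-free plates, every finite energy weak solution of the three-dimensional Boussinesq system tends to rest if $\Ra\le c\min\{E^{-4/3},(\Pra/E)^{4/5}\}$. Here $\Ra$, $\Pra$, $E$ are the Rayleigh, Prandtl and Ekman numbers, and $c$ is an absolute constant. For all values of the parameters, the Nusselt number satisfies $\Nus\le 1+C(1+\Pra^{-2})E^2\Ra^{5/2}$. In a bounded Lipschitz container with no-slip walls, global stability holds for $\Ra\le c\min\{E^{-1/2},(\Pra/E)^{2/3}\}$, and we show by an example that the exponent $1/2$ is optimal.
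\end{abstract}

\tableofcontents

\section{Introduction}
\label{i}

We consider thermal convection in a rapidly rotating fluid, a basic model for planetary and stellar interiors. The linear theory of Chandrasekhar \cite{Cha} shows that rotation delays the onset of convection. It says nothing about large disturbances, and Veronis \cite{Ver1,Ver2} found motions of finite amplitude below the linear threshold. Our subject is the corresponding nonlinear question: \emph{for a given heating and a given finite Prandtl number, does sufficiently fast rotation bring every motion to rest?}

The velocity $\vu=[\vu_h,w]$ and the temperature $T$, functions of $t$ and $\vc{x}=[\vc{x}_h,z]\in\Omega\subset\R^3$, obey the dimensionless Boussinesq system
\begin{gather}
\frac1{\Pra}\left(\partial_t\vu+\vu\cdot\nabla\vu\right)+\frac1E\,\ez\times\vu+\nabla p=\Delta\vu+\Ra\,T\vc{g},\qquad \Div\vu=0,\label{i1}\\
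\partial_tT+\vu\cdot\nabla T=\Delta T,\label{i2}
\end{gather}
where $-\vc{g}$ is the gravity and $\Ra,\Pra,E>0$. We write $T=\tilde T+\theta$, where $\tilde T$ is the temperature of the fluid at rest, and impose
\begin{equation}\label{i3}
\theta|_\Gamma=0,\qquad \nabla\theta\cdot\vc{n}|_{\partial\Omega\setminus\Gamma}=0 .
\end{equation}
Two geometries will be treated.

\medskip
\noindent{\bf (L) The layer.} Here $\Omega=\Omega_h\times(0,1)$, where $\Omega_h$ is a flat torus with arbitrary periods, $\Gamma=\partial\Omega$, $\vc{g}=\ez$ and $\tilde T=1-z$. The plates are either both no-slip, $\vu=0$, or both stress-free, $w=0$, $\partial_z\vu_h=0$.

\medskip
\noindent{\bf (C) The container.} Here $\Omega$ is a bounded Lipschitz domain, $\vu|_{\partial\Omega}=0$, and $\Gamma\subset\partial\Omega$ has positive surface measure. We suppose that $\vc{g}\in W^{1,\infty}(\Omega;\R^3)$, that $\tilde T\in W^{2,\infty}(\Omega)$ is harmonic with zero normal derivative off $\Gamma$, that $0\le\tilde T\le1$, and that $\tilde T\vc{g}$ is a gradient. Examples are a cylinder with conducting or insulating side wall and a spherical shell with radial gravity.

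\medskip
The difficulty is that the Coriolis force does no work. The energy method of Joseph \cite{Jos} therefore yields a threshold that is independent of $E$. Galdi and Straughan \cite{GaSt} obtained stabilization by rotation from a generalized energy coupling the vertical vorticity with the temperature; see also Mulone and Rionero \cite{MuRi}, Galdi and Padula \cite{GaPa}, Kaiser and Xu \cite{KaXu}. These results require the initial disturbance to be small. (The auxiliary system method of Rionero \cite{Rio} has been used to assert that linear and global thresholds coincide in stress-free layers. For the rotating layer at small $\Pra$, such a statement conflicts with the subcritical rolls of \cite{Ver1,Ver2}.)

The same obstacle appears in estimates of the heat transport. The bound $\Nus\le 1+C\Ra^{1/2}$ of Howard \cite{How} and Doering and Constantin \cite{DoCo} does not see the rotation. Bounds depending on $E$ were proved for $\Pra=\infty$ by Constantin, Hallstrom and Putkaradze \cite{CHP} and by Yan \cite{Yan}, and for asymptotically reduced models by Grooms and Whitehead \cite{GrWh} and Pachev et al.\ \cite{PWFG}. Tilgner \cite{Til} extends such bounds to large finite $\Pra$ and stress-free plates, relying on a pointwise velocity bound derived for $\Pra=\infty$. We refer to Arslan \cite{Ars} for an account of this subject. To our knowledge, for a fixed finite $\Pra$ neither a global stability threshold that diverges as $E\to0$ nor an unconditional bound on $\Nus$ that improves as $E\to0$ has been established. We prove both.

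Our approach has a parallel in the treatment of buoyancy in the presence of fast waves by Feireisl, Klein, Novotn\'y and Zatorska \cite{FKNZ}, in their work on the anelastic limit. They control the buoyancy by combining the energy with quadratic and pointwise bounds on the transported temperature. They then remove the fast waves from time averages without solving the wave equation. By the RAGE theorem it is enough that the propagator has no eigenvectors, and an eigenvector is excluded because it would be constant in a direction in which it must decay.

In our problem the propagator is the Coriolis operator. The temperature is a slow variable, so only the frequency zero matters. Since
\begin{equation}\label{i4}
\curl(\ez\times\vu)=-\partial_z\vu\qquad\mbox{if }\Div\vu=0,
\end{equation}
a null vector is constant along the axis. It therefore vanishes in case (C) and is horizontal in case (L). In both cases the buoyancy does no work on it. By duality, the buoyancy force is close to the Coriolis force of an admissible velocity field depending linearly on $\theta$. Testing (\ref{i1}) with this field turns the work of buoyancy into a time derivative, up to small errors.

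To obtain a statement for fixed $E$ and infinite time, we need more than this soft argument: every error must be bounded by a small multiple of the dissipation, whatever the size of $\vu$. We construct the test field explicitly. The cubic errors then always contain one factor $\theta$, which is controlled by the maximum principle.

Section \ref{w} fixes the class of solutions and contains the statements. In Section \ref{R} we derive a corrected energy inequality and a stability criterion. These are applied to the layer in Section \ref{L} and to containers in Section \ref{D}. Section \ref{C} describes what remains open.

\section{Weak solutions, main results}
\label{w}

We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\Omega)$.

\subsection{Finite energy weak solutions}

Let $W=\{\theta\in W^{1,2}(\Omega):\theta|_\Gamma=0\}$. For no-slip walls, let $V$ be the space of solenoidal fields in $W^{1,2}_0(\Omega;\R^3)$. For stress-free plates, let $V$ consist of the solenoidal fields in $W^{1,2}(\Omega;\R^3)$ with $w|_{\partial\Omega}=0$ and $\int_\Omega\vu_h=0$. The last condition is no restriction: the mean velocity performs a free inertial oscillation, and we may move with it. By Poincar\'e's inequality, $\|\nabla\cdot\|$ is a norm on $V$ and on $W$. Let $H$ be the closure of $V$ in $L^2$.

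A \emph{weak solution} is a pair
\[
\vu\in C_{\rm weak}([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V),\quad
\theta\in C_{\rm weak}([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);W)
\]
such that, in $\mathcal{D}'(0,\infty)$ and for all $\vc{\varphi}\in V$, $\phi\in W$,
\begin{gather}
\frac1{\Pra}\Big[\frac{\rm d}{{\rm d}t}(\vu,\vc{\varphi})+(\vu\cdot\nabla\vu,\vc{\varphi})\Big]+\frac1E(\ez\times\vu,\vc{\varphi})+(\nabla\vu,\nabla\vc{\varphi})=\Ra\,(\theta\vc{g},\vc{\varphi}),\label{w1}\\
\frac{\rm d}{{\rm d}t}(\theta,\phi)-(\theta\vu,\nabla\phi)+(\nabla\theta,\nabla\phi)=-(\vu\cdot\nabla\tilde T,\phi).\label{w2}
\end{gather}
It is a \emph{finite energy weak solution} if it has two further properties. First,
\begin{align}
\Big[\frac{\|\vu\|^2}{2\Pra}\Big]_s^\tau+\int_s^\tau\|\nabla\vu\|^2\dd t&\le\Ra\int_s^\tau(\theta\vc{g},\vu)\dd t,\label{w3}\\
\Big[\frac{\|\theta\|^2}{2}\Big]_s^\tau+\int_s^\tau\|\nabla\theta\|^2\dd t&\le-\int_s^\tau(\theta\nabla\tilde T,\vu)\dd t\label{w4}
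\end{align}
for $s=0$ and a.a.\ $s>0$, and all $\tau>s$. Second, it obeys the maximum principle in the form
\begin{equation}\label{w5}
\|\vartheta(t)\|\to0\ \mbox{ as }t\to\infty,\qquad\mbox{where }\vartheta=\max\{T-1,0\}+\min\{T,0\}.
\end{equation}
Note that $|\theta-\vartheta|\le1$. In particular, $\|\theta(t)\|$ is bounded on $[0,\infty)$.

\begin{Remark}
These are the usual Leray--Hopf solutions, and they exist for all data in $H\times L^2(\Omega)$. One uses a Galerkin scheme for $\vu$ and solves (\ref{w2}) exactly. For the approximations, the choice $\phi=\vartheta$ gives $\|\vartheta(t)\|\le e^{-\lambda t}\|\vartheta(0)\|$ with $\lambda=\lambda(\Omega,\Gamma)>0$, and this passes to the limit by convexity. Every stationary weak solution has finite energy in the above sense, since $\vu$, $\theta$ and $\vartheta$ are then admissible test functions.
\end{Remark}

In the layer, the Nusselt number of a solution is
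\begin{equation}\label{w6}
\Nus=1+\limsup_{\tau\to\infty}\langle w\theta\rangle_\tau,\qquad
\langle f\rangle_\tau=\frac1{\tau|\Omega|}\int_0^\tau\int_\Omega f\dd x\dd t .
\end{equation}

\subsection{Main results}

The first result concerns the classical rotating B\'enard problem.

\begin{Theorem}\label{T1}
There are absolute constants $c,C>0$, independent in particular of the horizontal periods, with the following property. Let $[\vu,\theta]$ be a finite energy weak solution in the layer {\rm (L)}, with no-slip or stress-free plates.
\begin{itemize}
\item[{\rm (i)}] If
\begin{equation}\label{m1}
\Ra\le c\min\left\{E^{-4/3},\ (\Pra/E)^{4/5}\right\},
\end{equation}
then $\|\vu(t)\|+\|\theta(t)\|\to0$ exponentially as $t\to\infty$.
\item[{\rm (ii)}] For all $\Ra,\Pra,E>0$,
\begin{equation}\label{m2}
\Nus\le1+C\min\left\{\Ra^{1/2},\ (1+\Pra^{-2})\,E^2\,\Ra^{5/2}\right\}.
\end{equation}
\end{itemize}
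\end{Theorem}

\begin{Remark}
For $\Pra\ge E^{-2/3}$, condition (\ref{m1}) reads $\Ra\le cE^{-4/3}$, which is the order of the linear threshold \cite{Cha}. In this range, part {\rm (i)} and the first bound in (\ref{m2}) give $\Nus\le1+CE^2\Ra^2$. For no-slip plates this bound was known for a reduced model with $\Pra=\infty$ \cite{PWFG}, while the bound of \cite{CHP} for the full system with $\Pra=\infty$ is of order $E\,\Ra^2$.
\end{Remark}

The second result needs no symmetry of the domain and no relation between gravity and the axis of rotation.

\begin{Theorem}\label{T2}
{\rm (i)} For every container {\rm (C)} there is $c=c(\Omega,\Gamma,\vc{g},\tilde T)>0$ such that, if
\begin{equation}\label{m3}
\Ra\le c\min\left\{E^{-1/2},\ (\Pra/E)^{2/3}\right\},
\end{equation}
then $\|\vu(t)\|+\|\theta(t)\|\to0$ exponentially for every finite energy weak solution.

{\rm (ii)} Let $\Omega=(0,1)^3$, $\vc{g}=\vc{e}_1$, $\tilde T=1-x_1$, and let $\Gamma$ consist of the faces $x_1=0$ and $x_1=1$. For small $E$ there are numbers $R_E$, with
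\[
E^{1/2}R_E\to4\sqrt2\,\pi^2\quad\mbox{as }E\to0,
\]
such that for every $\Pra>0$ non-zero stationary solutions exist for some values of $\Ra$ arbitrarily close to $R_E$.
\end{Theorem}

Thus, for fixed $\Pra$ and $E\to0$, the global stability threshold of every container is at least of order $E^{-1/2}$, and for the cube it is exactly of this order.

\section{Corrected energy, decay}
\label{R}

We set $\ep=E/\Pra$ and introduce the energy and the dissipation
\[
\mathcal{E}=\frac{\|\vu\|^2}{2\Pra\,\Ra}+\frac{\|\theta\|^2}2,\qquad
\mathcal{D}=\frac{\|\nabla\vu\|^2}{\Ra}+\|\nabla\theta\|^2 .
\]
By (\ref{w3}) and (\ref{w4}),
\begin{equation}\label{R1}
\big[\mathcal{E}\big]_s^\tau+\int_s^\tau\mathcal{D}\dd t\le\int_s^\tau\big(\theta(\vc{g}-\nabla\tilde T),\vu\big)\dd t .
\end{equation}
We cancel the right-hand side by adding a small bilinear term to $\mathcal{E}$. Corrections of this kind are familiar in fast singular limits, see Schochet \cite{Sch}, and a local coupling of vorticity and temperature occurs in \cite{GaSt}. Ours will be nonlocal and smoothing.

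\subsection{Corrected energy inequality}

\begin{Definition}\label{Dcor}
Let $\vc{G}\in L^\infty(\Omega;\R^3)$. Let $\K:L^2(\Omega)\to V$ be a bounded linear operator whose $L^2$-adjoint $\K^*$ is bounded from $V$ to $Y=W\cap W^{1,3}(\Omega)$. Put
\[
\mathcal{N}(\vu,\xi)=(\xi\vu,\nabla\K^*\vu)-(\vu\cdot\nabla\vu,\K\xi).
\]
We call $\K$ a \emph{corrector} for $\vc{G}$, with constants $\alpha,\beta,\kappa,\sigma,\gamma>0$, if
\begin{gather}
|(\theta\vc{G},\vu)-(\ez\times\vu,\K\theta)|\le\alpha\|\nabla\vu\|\,\|\nabla\theta\|,\label{K1}\\
\|\nabla\K\theta\|\le\beta\|\nabla\theta\|,\qquad\|\nabla\K^*\vu\|\le\kappa\|\nabla\vu\|,\qquad|(\theta\vc{g},\K\theta)|\le\sigma\|\nabla\theta\|^2,\label{K2}\\
|\mathcal{N}(\vu,\xi)|+|(\vu\cdot\nabla\tilde T,\K^*\vu)|\le\gamma\|\nabla\vu\|^2\label{K3}
\end{gather}
for all $\vu\in V$, $\theta\in W$, and all measurable $\xi$ with $|\xi|\le1$. Its \emph{defect} is the number
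\begin{equation}\label{R2}
q=(\alpha+E\beta+\ep\kappa)\,\Ra^{1/2}+(E\sigma+2\ep\gamma)\,\Ra .
\end{equation}
\end{Definition}

The sum of correctors for two fields is a corrector for their sum, and the defects add.

\begin{Lemma}\label{L1}
Let $\K$ be a corrector for $\vc{G}$ with defect $q$, and let $[\vu,\theta]$ be a finite energy weak solution. Then there is $t_0>0$ such that
\begin{equation}\label{R3}
\ep\big[(\vu,\K\theta)\big]_s^\tau+\int_s^\tau(\theta\vc{G},\vu)\dd t\le q\int_s^\tau\mathcal{D}\dd t\qquad\mbox{for all }\tau>s\ge t_0 .
\end{equation}
\end{Lemma}

\begin{proof}
Since $\K$ is compact as an operator into $L^2$, the function $M=(\vu,\K\theta)$ is continuous in time. Equation (\ref{w1}) gives $\partial_t\vu\in L^{4/3}_{\rm loc}(V')$, while $\K\theta\in L^\infty(V)$. As $\theta\vu\in L^2_{\rm loc}(L^{3/2})$, equation (\ref{w2}) gives $\partial_t\theta\in L^2_{\rm loc}(Y')$, while $\K^*\vu\in L^2_{\rm loc}(Y)$. We mollify $\vu$ and $\theta$ in time and pass to the limit in these pairs of spaces, using $L^4_{\rm loc}(V)$ for $\K\theta$. This shows that
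\[
M'=\langle\partial_t\vu,\K\theta\rangle+\langle\partial_t\theta,\K^*\vu\rangle\quad\mbox{in }L^1_{\rm loc}(0,\infty).
\]
Inserting the equations, we obtain
\begin{equation}\label{R4}
\begin{split}
\ep M'+(\ez\times\vu,\K\theta)={}&-E(\nabla\vu,\nabla\K\theta)+E\,\Ra\,(\theta\vc{g},\K\theta)-\ep(\nabla\theta,\nabla\K^*\vu)\\
&+\ep\,\mathcal{N}(\vu,\theta)-\ep(\vu\cdot\nabla\tilde T,\K^*\vu).
\end{split}
\end{equation}

We split $\mathcal{N}(\vu,\theta)=\mathcal{N}(\vu,\theta-\vartheta)+\mathcal{N}(\vu,\vartheta)$. The first part is covered by (\ref{K3}). For the second,
\[
|\mathcal{N}(\vu,\vartheta)|\le\|\vartheta\|\,\|\vu\|_{L^6}\|\nabla\K^*\vu\|_{L^3}+\|\vu\|_{L^3}\|\nabla\vu\|\,\|\K\vartheta\|_{L^6}\le C(\K,\Omega)\|\vartheta\|\,\|\nabla\vu\|^2 .
\]
By (\ref{w5}), this is at most $\gamma\|\nabla\vu\|^2$ after some time $t_0$. Hence (\ref{K1})--(\ref{K3}) and (\ref{R4}) yield, for a.a.\ $t>t_0$,
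\[
\ep M'+(\theta\vc{G},\vu)\le(\alpha+E\beta+\ep\kappa)\|\nabla\vu\|\,\|\nabla\theta\|+E\,\Ra\,\sigma\|\nabla\theta\|^2+2\ep\gamma\|\nabla\vu\|^2 .
\]
The right-hand side does not exceed $q\mathcal{D}$.
\end{proof}

\subsection{A criterion for global stability}

\begin{Lemma}\label{L2}
If $\vc{g}-\nabla\tilde T$ has a corrector with defect $q<1$, then $\mathcal{E}(t)\to0$ exponentially for every finite energy weak solution.
\end{Lemma}

\begin{proof}
The constants in this proof may depend on all parameters. Put $\mathcal{F}=\mathcal{E}+\ep(\vu,\K\theta)$. By (\ref{R1}) and (\ref{R3}),
\begin{equation}\label{R5}
\mathcal{F}(\tau)+(1-q)\int_s^\tau\mathcal{D}\dd t\le\mathcal{F}(s)\qquad\mbox{for a.a.\ }s>t_0\mbox{ and all }\tau>s.
\end{equation}
As $\|\theta\|$ is bounded, $\mathcal{F}$ is bounded below. Consequently $y(s)=\int_s^\infty\mathcal{D}\dd t$ is finite. Moreover $|\mathcal{F}|+\mathcal{E}\le C\mathcal{D}$ for a.a.\ times, so $\mathcal{F}(\tau_n)\to0$ along some sequence $\tau_n\to\infty$. Now (\ref{R5}) gives $(1-q)y\le C\mathcal{D}=-Cy'$ a.e.\ on $(t_0,\infty)$, and $y$ decays exponentially.

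Finally, (\ref{R1}) implies $\mathcal{E}(\tau)\le C\mathcal{D}(s)+Cy(s)$ for a.a.\ $s<\tau$. Averaging over $s\in(\tau-1,\tau)$, we get $\mathcal{E}(\tau)\le Cy(\tau-1)$.
\end{proof}

\begin{Remark}\label{Rzero}
For $\K=0$, all constants except $\alpha$ may be taken arbitrarily small, and Lemma \ref{L2} is the classical energy argument. It applies whenever $\alpha\Ra^{1/2}<1$. In the layer we may take $\alpha=2/\pi^2$, so the case $\Ra\le1$ is covered.
\end{Remark}

\section{The layer}
\label{L}

This section contains the proof of Theorem \ref{T1}. All constants $C$ are absolute. By Remark \ref{Rzero} we may assume $\Ra\ge1$, since $\Nus=1$ for a decaying solution. For $0<\delta\le1$ we use the weight
\[
b(z)=\frac2\delta\max\Big\{1-\frac z\delta,0\Big\},\qquad\int_0^1b\dd z=1,\qquad\int_0^1b^2\dd z=\frac4{3\delta},
\]
and the strip $S=\Omega_h\times(0,\delta)$. We write $\nabla_h^\perp=[-\partial_1,\partial_2,0]$ and $\zeta=\partial_1u_2-\partial_2u_1$.

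\subsection{Construction of the corrector}

\begin{Lemma}\label{L3}
Let $E\le1$ and $0<\ell\le\delta\le1$. The field $b(z)\ez$ has a corrector for which $\sigma$ is arbitrarily small and
\[
\alpha+E\beta\le C\Big(\frac{\ell^2}\delta+\frac E\ell+\frac{E^{3/4}}{\delta^{1/2}}\Big),\qquad\kappa=\frac C\ell,\qquad\gamma=\frac{C\delta}\ell .
\]
\end{Lemma}

\begin{proof}
Let $\eta$ be an even smooth probability density supported in the unit disc, and let $P$ be the horizontal convolution with $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$. For stress-free plates put $\chi=1$. For no-slip plates put $\chi(z)=\min\{z/h,1\}$ with $h=E^{1/2}$. Define
\begin{equation}\label{L4a}
J\theta=\int_z^1b(z')P\theta(\cdot,z')\dd z',\qquad\K\theta=\chi\nabla_h^\perp J\theta .
\end{equation}
Since $(\vu,\K\theta)=-(\zeta,\chi J\theta)$, the adjoint is
\begin{equation}\label{L4b}
\K^*\vu=-b(z)\int_0^z\chi(z')P\zeta(\cdot,z')\dd z' .
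\end{equation}
Both $\K\theta$ and $\K^*\vu$ vanish outside $S$ and satisfy the required boundary conditions. The operator $\K$ is bounded from $L^2$ to $V$. Since $P\zeta,\nabla_hP\zeta\in L^6$ for $\vu\in V$, the operator $\K^*$ is bounded from $V$ to $Y$. As $\K\theta$ is horizontal, $(\theta\vc{g},\K\theta)=0$.

\medskip
\noindent\emph{Step 1: the linear estimates.} The Cauchy--Schwarz inequality gives
\begin{equation}\label{L5}
\sup_z\|Jf(\cdot,z)\|_{L^2(\Omega_h)}+\ell\sup_z\|\nabla_hJf(\cdot,z)\|_{L^2(\Omega_h)}\le C\delta^{-1/2}\|f\| .
\end{equation}
As $\Div\vu=0$ and $w=0$ on the plates, we have $(\vu_h,\nabla_hJ\theta)=-(w,\partial_zJ\theta)=(bw,P\theta)$. Therefore
\begin{equation}\label{L6}
(bw,\theta)-(\ez\times\vu,\K\theta)=(bw,\theta-P\theta)+\big((1-\chi)\vu_h,J\nabla_h\theta\big).
\end{equation}
Since $\eta$ is even, the symbol of $1-P$ is bounded by $\ell^2|k|^2/2$. The first term on the right is thus at most $\ell^2\delta^{-1}\|\nabla\vu\|\,\|\nabla\theta\|$. The second occurs only for no-slip plates, where $\|\vu\|_{L^2(\{z<h\})}\le h\|\nabla\vu\|$. By (\ref{L5}), it is at most $Ch^{3/2}\delta^{-1/2}\|\nabla\vu\|\,\|\nabla\theta\|$.

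Next, $\K\theta=\chi J\nabla_h^\perp\theta$ and $\partial_z\K\theta=\chi'J\nabla_h^\perp\theta-\chi bP\nabla_h^\perp\theta$. Hence (\ref{L5}) and $\ell\le\delta$ give
\[
\|\nabla\K\theta\|\le C\big(\ell^{-1}+(h\delta)^{-1/2}\big)\|\nabla\theta\| .
\]
As $h^{3/2}=Eh^{-1/2}=E^{3/4}$, the bound on $\alpha+E\beta$ follows.

For $z\le\delta$, the integral in (\ref{L4b}) has norm at most $\delta^{1/2}\|\zeta\|$ in $L^2(\Omega_h)$, and a horizontal derivative costs a factor $C/\ell$. Using $b\le2/\delta$ and $|b'|\le2/\delta^2$, we get
\begin{equation}\label{L7}
\|\K^*\vu\|+\ell\|\nabla\K^*\vu\|\le C\|\nabla\vu\| .
\end{equation}
This gives $\kappa$, and also $|(\vu\cdot\nabla\tilde T,\K^*\vu)|=|(w,\K^*\vu)|\le C\|\nabla\vu\|^2$.

\medskip
\noindent\emph{Step 2: the cubic term, no-slip plates.} Let $|\xi|\le1$. Then $|J\xi|\le1$ and $|\K\xi|\le C/\ell$. Together with (\ref{L7}), this shows that
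\begin{equation}\label{L8}
|(\xi\vc{v},\nabla\K^*\vu)|+|(\vc{v}\cdot\nabla\vu,\K\xi)|\le\frac C\ell\|\vc{v}\|_{L^2(S)}\|\nabla\vu\|
\end{equation}
for any vector field $\vc{v}$. For no-slip plates we take $\vc{v}=\vu$ and use $\|\vu\|_{L^2(S)}\le\delta\|\nabla\vu\|$.

\medskip
\noindent\emph{Step 3: the cubic term, stress-free plates.} Let $\vc{U}(\vc{x}_h)=\delta^{-1}\int_0^\delta\vu_h\dd z$, viewed as a horizontal field. Then
\[
\|\vu-\vc{U}\|_{L^2(S)}\le C\delta\|\nabla\vu\|,\qquad\|\nabla_h\vc{U}\|_{L^2(\Omega_h)}\le\delta^{-1/2}\|\nabla\vu\| .
\]
After applying (\ref{L8}) to $\vc{v}=\vu-\vc{U}$, it remains to estimate
\[
I=(\xi\vc{U},\nabla_h\K^*\vu)-(\vc{U}\cdot\nabla_h\vu_h,\nabla_h^\perp J\xi).
\]
By density we may assume that $\vu$ is smooth in $\vc{x}_h$. Two horizontal integrations by parts give
\[
-(\vc{U}\cdot\nabla_h\vu_h,\nabla_h^\perp J\xi)=-(\zeta,\vc{U}\cdot\nabla_hJ\xi)+(r,J\xi),
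\]
where $r=\partial_1\vc{U}\cdot\nabla_hu_2-\partial_2\vc{U}\cdot\nabla_hu_1-\zeta\Div_h\vc{U}$. We have $|(r,J\xi)|\le\|r\|_{L^1(S)}\le C\|\nabla\vu\|^2$.

The other two terms form a commutator of the type used by DiPerna and Lions \cite{DL}. Since $\nabla\eta_\ell$ is odd, $I-(r,J\xi)$ equals
\[
\int_0^\delta\!\int_z^\delta b(z')\int_{\Omega_h}\int_{\R^2}\zeta(\vc{x}_h,z)\,\xi(\vc{x}_h-\vc{y},z')\big(\vc{U}(\vc{x}_h-\vc{y})-\vc{U}(\vc{x}_h)\big)\cdot\nabla\eta_\ell(\vc{y})\dd\vc{y}\dd\vc{x}_h\dd z'\dd z .
\]
Its modulus is at most
\[
\delta^{1/2}\|\zeta\|\,\|\nabla_h\vc{U}\|_{L^2(\Omega_h)}\int_{\R^2}|\vc{y}|\,|\nabla\eta_\ell|\dd\vc{y}\le C\|\nabla\vu\|^2 .
\]
As $\delta/\ell\ge1$, we have (\ref{K3}) with $\gamma=C\delta/\ell$ in both cases.
\end{proof}

Suppose now that $E\le1$ and $\Ra^{-1/2}\le\delta\le1$. We choose $\ell=a\,\delta^{1/2}\Ra^{-1/4}$ with $0<a\le1$. Then $\ell\le\delta$ and $\kappa\Ra^{1/2}\le C\gamma\Ra$. The term $\ell^2/\delta$ contributes $Ca^2$ to the defect. Fixing $a$ as a small absolute constant, we obtain a corrector for $b\ez$ with
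\begin{equation}\label{L9}
q\le\frac1{16}+C\delta^{-1/2}\left(E^{3/4}\Ra^{1/2}+E\,\Ra^{3/4}\right)+C\delta^{1/2}\ep\,\Ra^{5/4}.
\end{equation}

\subsection{Global stability}

Assume (\ref{m1}) with $c\le1$. Since $\Ra\ge1$, we have $E\le1$, and
\[
E^{3/4}\Ra^{1/2}\le E^{2/3}\Ra^{1/2}\le c^{1/2},\qquad E\,\Ra^{3/4}\le c^{3/4},\qquad\ep\,\Ra^{5/4}\le c^{5/4}.
\]
We take $\delta=1$. If $c$ is small, (\ref{L9}) provides a corrector $\K$ for $2(1-z)\ez$ with $q\le1/4$.

Consider the reflection
\[
\mathcal{R}\vu=[\vu_h,-w](\vc{x}_h,1-z),\qquad\mathcal{R}\theta=-\theta(\vc{x}_h,1-z).
\]
It preserves $V$, $W$ and all the norms involved, and it commutes with $\ez\times$ and with the transport terms. Hence $\mathcal{R}\K\mathcal{R}$ is a corrector for $2z\ez$ with the same constants. The sum $\K+\mathcal{R}\K\mathcal{R}$ is a corrector for $2\ez=\vc{g}-\nabla\tilde T$ with defect at most $1/2$. Part (i) of Theorem \ref{T1} now follows from Lemma \ref{L2}.

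\subsection{Heat transport}

Put $N=\Nus-1$. Since $\|\theta\|$ is bounded, (\ref{w3}) gives $\|\vu(\tau)\|^2+\int_0^\tau\|\nabla\vu\|^2\dd t=O(\tau)$ as $\tau\to\infty$. Thus $N$ is finite, and by (\ref{w3}), (\ref{w4}),
\begin{equation}\label{N1}
\limsup_{\tau\to\infty}\langle|\nabla\vu|^2\rangle_\tau\le\Ra\,N,\qquad\limsup_{\tau\to\infty}\langle|\nabla\theta|^2\rangle_\tau\le N .
\end{equation}

As in Doering and Constantin \cite{DoCo} and Seis \cite{Sei}, we evaluate the heat flux near a plate. We take $\phi=\int_0^z(b-1)\dd z'$ in (\ref{w2}). Since $w$ has zero horizontal mean and $\int_\Omega\partial_z\theta=0$, we find
\[
\langle w\theta\rangle_\tau=\langle bw\theta\rangle_\tau-\langle b\,\partial_z\theta\rangle_\tau+O(1/\tau).
\]
By (\ref{N1}), the upper limit of $|\langle b\,\partial_z\theta\rangle_\tau|$ is at most $N/2+2/(3\delta)$. Consequently,
\begin{equation}\label{N2}
\limsup_{\tau\to\infty}\langle bw\theta\rangle_\tau\le\frac N4\qquad\mbox{implies}\qquad N\le\frac3\delta .
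\end{equation}
Poincar\'e's inequality in $S$ gives $|(bw,\theta)|\le2\delta\|\nabla\vu\|\,\|\nabla\theta\|$. So $\delta=\Ra^{-1/2}/8$ is admissible in (\ref{N2}), and we recover the classical bound $N\le24\,\Ra^{1/2}$.

Rotation allows a thicker strip. If $b\ez$ has a corrector with defect $q$, then $(\vu,\K\theta)(\tau)=O(\tau^{1/2})$, and Lemma \ref{L1} together with (\ref{N1}) gives $\limsup\langle bw\theta\rangle_\tau\le2qN$. Hence $N\le3/\delta$ whenever $q\le1/8$.

Set $X=(E^2+\ep^2)\Ra^{5/2}$, and let $c_1\le1$ be a small absolute constant. We must show that $N\le CX$, and we distinguish three cases.
\begin{itemize}
\item If $X\ge c_1\Ra^{1/2}$, the classical bound gives $N\le24X/c_1$.
\item If $X\le c_1$, then $E\le1$ and $\Ra\le c_1^{2/5}\min\{E^{-4/5},\ep^{-4/5}\}$. Thus (\ref{m1}) holds, and $N=0$.
\item If $c_1<X<c_1\Ra^{1/2}$, we take $\delta=c_1/X\in(\Ra^{-1/2},1)$. Here $E\le E\,\Ra\le c_1^{1/2}$, and (\ref{L9}) yields
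\[
q\le\frac1{16}+C\left((E\,\Ra)^{3/4}+E\,\Ra+(\delta X)^{1/2}\right)\le\frac1{16}+Cc_1^{3/8}\le\frac18 .
\]
Therefore $N\le3X/c_1$.
\end{itemize}
This completes the proof of Theorem \ref{T1}.

\section{General containers}
\label{D}

We turn to Theorem \ref{T2}. Constants may now depend on $\Omega$, $\Gamma$, $\vc{g}$ and $\tilde T$. For $0<h\le1$, let $\Sigma_h=\{\vc{x}\in\Omega:\operatorname{dist}(\vc{x},\partial\Omega)<h\}$. We use two standard inequalities for Lipschitz domains:
\begin{equation}\label{D1}
\|\vu\|_{L^2(\Sigma_h)}\le Ch\|\nabla\vu\|\ \mbox{ for }\vu\in V,\qquad\|f\|_{L^2(\Sigma_h)}\le Ch^{1/2}\|f\|_{W^{1,2}(\Omega)}.
\end{equation}
We fix $\chi_h\in C_c^\infty(\Omega;[0,1])$ with $\chi_h=0$ on $\Sigma_{h/2}$, $\chi_h=1$ on $\Omega\setminus\Sigma_h$, and $|\nabla^j\chi_h|\le Ch^{-j}$ for $j=1,2$. In this section $\eta_\ell$ is a standard even mollifier on $\R^3$, supported in the ball of radius $\ell$. Elements of $V$ and functions with compact support in $\Omega$ are extended by zero.

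\subsection{Global stability}

\begin{Lemma}\label{L4}
For $0<h\le1$, the field $\vc{G}=\vc{g}-\nabla\tilde T$ has a corrector with
\[
\alpha=Ch^{1/2},\qquad\beta=Ch^{-3/2},\qquad\kappa=\sigma=\gamma=Ch^{-1/2}.
\]
\end{Lemma}

\begin{proof}
Let $\ell=h^{1/2}\ge h$. Define
\[
\vc{\Psi}=\int_{-\infty}^z\eta_\ell*(\chi_\ell\,\theta\vc{G})\dd z',\qquad\K\theta=\curl(\chi_h\vc{\Psi}),
\]
so that
\[
\K^*\vu=\chi_\ell\,\vc{G}\cdot\Big(\eta_\ell*\int_z^\infty\chi_h\curl\vu\dd z'\Big).
\]
Both $\K\theta$ and $\K^*\vu$ are Lipschitz with compact support in $\Omega$, and the mapping properties in Definition \ref{Dcor} hold. Moreover,
\begin{equation}\label{D2}
\|\K^*\vu\|+\ell\|\nabla\K^*\vu\|\le C\|\nabla\vu\|,
\end{equation}
which gives $\kappa$.

For $\theta\in W$, let $\bar\theta$ be an extension to $\R^3$, supported in a fixed ball, with $\|\bar\theta\|_{W^{1,2}}\le C\|\nabla\theta\|$. Let $m_\ell$ be the normalized indicator function of the ball of radius $\ell$, and put
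\[
\Theta(\vc{x}_h)=\int_\R m_\ell*|\bar\theta|\dd z .
\]
Then $\|\Theta\|_{W^{1,2}(\Omega)}\le C\|\nabla\theta\|$, and $|\nabla^j\vc{\Psi}|\le C\ell^{-j}\Theta$ for $j=0,1,2$. It follows that
\begin{equation}\label{D3}
|\nabla^j(\chi_h\vc{\Psi})|\le C\left(\ell^{-j}+h^{-j}1_{\Sigma_h}\right)\Theta,\qquad j=1,2 .
\end{equation}
By the second inequality in (\ref{D1}), $\|\K\theta\|+h\|\nabla\K\theta\|\le Ch^{-1/2}\|\nabla\theta\|$. This gives $\sigma$ and $\beta$.

By (\ref{i4}), $(\ez\times\vu,\K\theta)=-(\partial_z\vu,\chi_h\vc{\Psi})$. Also, $-(\partial_z\vu,\vc{\Psi})=(\theta\vc{G},\chi_\ell\,\eta_\ell*\vu)$. Therefore
\[
(\theta\vc{G},\vu)-(\ez\times\vu,\K\theta)=(\theta\vc{G},\vu-\chi_\ell\,\eta_\ell*\vu)-\big(\partial_z\vu,(1-\chi_h)\vc{\Psi}\big).
\]
In view of (\ref{D1}), we have $\|\vu-\chi_\ell\,\eta_\ell*\vu\|\le C\ell\|\nabla\vu\|$ and $\|\vc{\Psi}\|_{L^2(\Sigma_h)}\le Ch^{1/2}\|\nabla\theta\|$. This gives $\alpha$.

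Finally, if $\theta$ is replaced by a function $\xi$ with $|\xi|\le1$, then (\ref{D3}) holds with $1$ in place of $\Theta$. Hence
\[
|(\vu\cdot\nabla\vu,\K\xi)|\le C\left(\ell^{-1}\|\vu\|+h^{-1}\|\vu\|_{L^2(\Sigma_h)}\right)\|\nabla\vu\|\le C\ell^{-1}\|\nabla\vu\|^2 .
\]
The remaining terms in (\ref{K3}) obey the same bound by (\ref{D2}).
\end{proof}

Let $a\in(0,1]$ be a small constant. If $\Ra\le a^2$, Remark \ref{Rzero} applies. Otherwise we take $h=a^2/\Ra$ in Lemma \ref{L4}. Using $\Ra^{1/2}\ge a$, we obtain from (\ref{R2})
\[
q\le C\left(a+a^{-3}E\,\Ra^2+a^{-2}\ep\,\Ra^{3/2}\right).
\]
We first fix $a$, and then $c$ in (\ref{m3}), so that $q<1$. Lemma \ref{L2} yields part (i) of Theorem \ref{T2}.

\subsection{Steady flow in a cube}

For the rest of this section we work in the setting of Theorem \ref{T2}(ii), with $h=E^{1/2}$ small. The solutions we seek are rolls parallel to the axis, resisted mainly by Ekman friction. This mechanism is known from the formal analysis of Busse \cite{Bus}.

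For $\vc{f}\in V'$, the Lax--Milgram lemma provides a unique $\vu=\mathcal{S}_E\vc{f}\in V$ with
\begin{equation}\label{S1}
E^{-1}(\ez\times\vu,\vc{\varphi})+(\nabla\vu,\nabla\vc{\varphi})=\langle\vc{f},\vc{\varphi}\rangle\qquad\mbox{for all }\vc{\varphi}\in V .
\end{equation}
Let $\Pi$ be the orthogonal projection of $L^2(\Omega;\R^3)$ onto
\[
H_0=\left\{\nabla_h^\perp\psi:\ \psi=\psi(\vc{x}_h)\in W^{1,2}_0((0,1)^2)\right\}.
\]

\begin{Lemma}\label{L5b}
The operators $h^{-1}\mathcal{S}_E$ are uniformly bounded on $L^2(\Omega;\R^3)$, and $h^{-1}\mathcal{S}_E\vc{f}\to2^{-1/2}\Pi\vc{f}$ weakly in $L^2$ as $E\to0$, for every $\vc{f}\in L^2$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the bound.} Let $\vu=\mathcal{S}_E\vc{f}$ and $A=\|\nabla\vu\|$, so that $A^2=(\vc{f},\vu)$. The field $\vc{v}=\eta_{h/4}*(\chi_h\vu)\in C_c^\infty(\Omega;\R^3)$ satisfies
\[
\|\vc{v}\|\le\|\vu\|,\qquad h^{-1}\|\vu-\vc{v}\|+\|\nabla\vc{v}\|+h\|\nabla^2\vc{v}\|\le CA .
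\]
Let $\vc{\Phi}=\int_0^z\vc{v}\dd z'$. Let $\rho(z)$ be a smooth cut-off at scale $h$, equal to $1$ for $z\le1-h$ and to $0$ near $z=1$. Put $\vc{\varphi}=\curl(\rho\vc{\Phi})\in V$. Since $\|\vc{\Phi}\|_{L^2(\{z>1-h\})}\le h^{1/2}\|\vu\|$, we have
\[
\|\vc{\varphi}\|+h\|\nabla\vc{\varphi}\|\le C(A+h^{-1/2}\|\vu\|).
\]
Using (\ref{i4}) and (\ref{S1}), we get
\begin{align*}
\|\vu\|^2&=(\vu,\vu-\vc{v})-(\partial_z\vu,(1-\rho)\vc{\Phi})+h^2\big[(\vc{f},\vc{\varphi})-(\nabla\vu,\nabla\vc{\varphi})\big]\\
&\le Ch^{1/2}A\|\vu\|+C\big(h^2\|\vc{f}\|+hA\big)\big(A+h^{-1/2}\|\vu\|\big).
\end{align*}
Thus $\|\vu\|^2\le C(hA^2+h^3\|\vc{f}\|^2)$. As $A^2\le\|\vc{f}\|\,\|\vu\|$, we conclude that $\|\vu\|\le Ch\|\vc{f}\|$.

\medskip
\noindent\emph{Step 2: the limit.} Let $\vc{v}_0\in H$ be a weak limit point of $\vu/h$. Testing (\ref{S1}) with the curl of a fixed field in $C_c^\infty(\Omega;\R^3)$ gives $\partial_z\vc{v}_0=0$. Moreover, $\vc{v}_0$ is orthogonal to $\nabla\phi$ and to $\nabla(z\phi)$ for all smooth $\phi(\vc{x}_h)$. Hence $\vc{v}_0\in H_0$.

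We identify $\vc{v}_0$ by means of test functions with the classical Ekman profile, cf.\ Grenier and Masmoudi \cite{GrMa}. Set
\[
\mu=\frac{e^{{\rm i}\pi/4}}h,\qquad m=\frac2\mu\tanh\frac\mu2,\qquad d=\frac{\operatorname{Im}m}{1-\operatorname{Re}m}=-\sqrt2\,h\,(1+o(1)),
\]
\[
Z(z)=-(1+{\rm i}d)\,\frac{\cosh(\mu(z-\frac12))}{\cosh(\mu/2)},\qquad a_1=1+\operatorname{Re}Z,\qquad a_2=\int_0^z(d+\operatorname{Im}Z)\dd z' .
\]
Since $\int_0^1Z\dd z=-(1+{\rm i}d)m$, the functions $a_1$, $a_2$, $a_2'$ vanish at $z=0$ and $z=1$. For $\psi\in C_c^\infty((0,1)^2)$, the field
\[
\vc{\varphi}=a_1\nabla_h^\perp\psi+a_2'\nabla\psi-a_2\,\Delta_h\psi\,\ez
\]
therefore belongs to $V$. From $Z''={\rm i}Z/E$ we compute
\[
-\frac1E\,\ez\times\vc{\varphi}-\Delta\vc{\varphi}=\frac1E\nabla\psi-\frac dE\nabla_h^\perp\psi+a_2''\,\Delta_h\psi\,\ez-\Delta_h\vc{\varphi}.
\]
We have $\|Z\|_{L^2(0,1)}+h\|Z'\|_{L^2(0,1)}\le Ch^{1/2}$. So $\vc{\varphi}\to\nabla_h^\perp\psi$ in $L^2$, and the last two terms above are $O(h^{-1/2})$ in $L^2$. Since $(\vu,\nabla\psi)=0$ and $\|\vu\|=O(h)$, equation (\ref{S1}) becomes
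\[
(\vc{f},\vc{\varphi})=-\frac dh\Big(\frac{\vu}h,\nabla_h^\perp\psi\Big)+O(h^{1/2}).
\]
In the limit, $(\vc{f},\nabla_h^\perp\psi)=\sqrt2\,(\vc{v}_0,\nabla_h^\perp\psi)$, that is, $\vc{v}_0=2^{-1/2}\Pi\vc{f}$.
\end{proof}

\subsection{Optimality of the exponent}

Let $\mathcal{G}:W'\to W$ be defined by $(\nabla\mathcal{G}f,\nabla\phi)=\langle f,\phi\rangle$ for $\phi\in W$. Consider the compact operators on $W$ given by
\[
\mathcal{T}_E\theta=h^{-1}\mathcal{G}\big(\vc{e}_1\cdot\mathcal{S}_E(\theta\vc{e}_1)\big),\qquad
\mathcal{T}_0\theta=2^{-1/2}\mathcal{G}\big(\vc{e}_1\cdot\Pi(\theta\vc{e}_1)\big).
\]
We have
\[
\big(\nabla(\mathcal{T}_E-\mathcal{T}_0)\theta,\nabla\phi\big)=\big((h^{-1}\mathcal{S}_E-2^{-1/2}\Pi)(\theta\vc{e}_1),\phi\vc{e}_1\big).
\]
As the unit ball of $W$ is compact in $L^2$, Lemma \ref{L5b} shows that $\mathcal{T}_E\to\mathcal{T}_0$ in operator norm.

The functions $\sin(j\pi x_1)\cos(k\pi x_2)\cos(n\pi z)$, with $j\ge1$ and $k,n\ge0$, form an orthogonal basis of $W$. For such a function $\theta$, the quantity $\vc{e}_1\cdot\Pi(\theta\vc{e}_1)$ equals $0$ if $n\ge1$, and $k^2(j^2+k^2)^{-1}\theta$ if $n=0$. So $\mathcal{T}_0$ is self-adjoint, and its non-zero eigenvalues are
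\[
\frac{k^2}{\sqrt2\,\pi^2(j^2+k^2)^2},\qquad j,k\ge1 .
\]
Up to the factor $\sqrt2$, this is the spectrum of Lapwood's problem for a porous medium \cite{Lap}. The largest eigenvalue, $\lambda_0=(4\sqrt2\,\pi^2)^{-1}$, occurs only for $j=k=1$. By continuity of the Riesz projection, a small disc around $\lambda_0$ contains, for small $E$, exactly one eigenvalue $\lambda_E$ of $\mathcal{T}_E$. It is algebraically simple, and $\lambda_E\to\lambda_0$. It is real because $\mathcal{T}_E$ is a real operator. We put $R_E=(h\lambda_E)^{-1}$.

We now use Krasnosel'skii's bifurcation theorem (see Rabinowitz \cite[Theorem 1.3]{Rab}).

\begin{Theorem}\label{TK}
Let $\mathcal{L}$ be a compact linear operator on a real Banach space, and let $\mathcal{Q}$ be a continuous compact map with $\mathcal{Q}(x)=o(\|x\|)$ as $x\to0$. If $1/R$ is a real eigenvalue of $\mathcal{L}$ of odd algebraic multiplicity, then the equation $x=r\mathcal{L}x+\mathcal{Q}(x)$ has solutions $x\ne0$ with $(r,x)$ arbitrarily close to $(R,0)$.
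\end{Theorem}

With $\vc{Q}(\vu)=-\Pra^{-1}\mathcal{S}_E\Div(\vu\otimes\vu)$, the stationary form of (\ref{w1}), (\ref{w2}) is equivalent to
\[
\vu=\Ra\,\mathcal{S}_E(\theta\vc{e}_1)+\vc{Q}(\vu),\qquad
\theta=\Ra\,h\mathcal{T}_E\theta+\mathcal{G}\big(\vc{e}_1\cdot\vc{Q}(\vu)-\Div(\theta\vu)\big).
\]
The quadratic terms are continuous and compact on $V\times W$, because $W^{1,2}$ embeds compactly in $L^4$. The linear part $\mathcal{L}[\vu,\theta]=[\mathcal{S}_E(\theta\vc{e}_1),h\mathcal{T}_E\theta]$ is compact and triangular, with diagonal blocks $0$ and $h\mathcal{T}_E$. Hence $1/R_E$ is an algebraically simple eigenvalue of $\mathcal{L}$, and Theorem \ref{TK} applies. This completes the proof of Theorem \ref{T2}.

\section{Concluding remarks}
\label{C}

Theorems \ref{T1} and \ref{T2} answer the question of Section \ref{i} for every Prandtl number. They do not determine the order of the global threshold in the layer when $\Pra$ is fixed. There remains a gap between our $E^{-4/5}$ and the linear value $E^{-4/3}$. The loss comes only from the cubic term in (\ref{L8}): the corrector compares vorticity and temperature at different heights, and vertical shear displaces one relative to the other. We do not know whether convection can be sustained in this gap.

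For the same reason, (\ref{m2}) improves on the classical bound only when $\Ra$ is small compared with $\min\{1,\Pra\}/E$. For fixed $\Pra$ and small $E$ this range lies below the linear threshold, so the new bound limits the heat carried by subcritical motions. A bound reflecting the rotation above the linear threshold, at fixed $\Pra$, is still missing.

Finally, the only property of the Coriolis operator behind the construction is that buoyancy does no work on its null vectors of finite dissipation. This is close in spirit to the criterion of Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ} for enhanced relaxation of a passive scalar, which is based on the RAGE theorem as well.

\end{document}
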